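\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,esint,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\vmin}{\underline{v}}
\newcommand{\vmax}{\overline{v}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\div}{\operatorname{div}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Loss of regularity with steady velocity field]
{Loss of regularity for the continuity equation\\ with steady velocity field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the continuity equation in dimension $d\ge2$ with a time-independent,
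divergence-free velocity field. For every non-constant initial datum with some
Sobolev regularity, we construct such a field for which the solution has no
Sobolev regularity of positive order at any time $t\neq0$. The field lies in
$W^{1,p}$ for all $p<\infty$ and has any prescribed modulus of continuity weaker
than log-Lipschitz. We determine all the spaces $W^{r,p}$, with $r\ge1$ and
$p<\infty$, in which a steady field can cause this total loss: the condition is
$r=1$ if $d=2$, and $(r-1)p<d$ if $d\ge3$. In the plane, a compactly supported
steady field that lies in every $W^{1,m}$, $m<\infty$, and in $W^{r,p}$ with
$0<(r-1)p<2$, keeps Lipschitz data in $H^s_\loc$ for $s<(r-1)p/4$. This exponent
is sharp.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the problem
\begin{equation}\label{e:ce}
\partial_t\theta+\div(v\theta)=0,\qquad \theta(0,\cdot)=\bar\theta,
\end{equation}
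in $\R^d$, $d\ge2$, for a divergence-free velocity field $v$. We are interested
in \emph{steady} fields, $v=v(x)$. If such a field is bounded, compactly
supported and of class $W^{1,1}$, the theory of DiPerna and Lions \cite{DL}
provides a unique measure-preserving flow $X_t$, which is stable under smooth
approximation of $v$. By \emph{the solution} of \eqref{e:ce} we mean
$\theta(t,\cdot)=\bar\theta\circ X_{-t}$. It is the only renormalized solution,
and the only bounded one when $\bar\theta$ is bounded.

A Lipschitz field has a Lipschitz flow, and a log-Lipschitz field has a H\"older
flow \cite[Chapter~3]{BCD}. In both cases a smooth datum keeps some Sobolev
regularity for all times. Alberti, Crippa and Mazzucato showed that this fails
for Sobolev fields. In \cite[Theorem~1]{ACM} they construct one datum
$\bar\theta\in C^\infty_c$ and one time-dependent field, bounded in $W^{1,p}$
for all $p<\infty$, such that $\theta(t,\cdot)\notin H^s$ for all $s,t>0$. For
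fields in $W^{r,p}$ with $0<(r-1)p<d$ they obtain a partial loss. Their proof
rescales the time-dependent exponential mixers of \cite{ACMmix}.

Jabin \cite{Jab} had given an example of a Sobolev field with a non-Sobolev
flow. Bru\`e and Nguyen found the sharp logarithmic regularity that survives
\cite{BN1}, and studied fields with exponentially integrable gradient
\cite{BN2}. Ghisi and Gobbino \cite{GG} proved that the loss is residual.
Crippa, Elgindi, Iyer and Mazzucato \cite{CEIM} treated every non-constant datum
in $H^1_\loc$, with a field in all the spaces $W^{r,p}$ with $(r-1)p<d$, but
they show only that the solution leaves $H^1_\loc$. All these examples use
time-dependent fields.

Steady fields are more rigid, especially in the plane, where the trajectories
lie on the level sets of a stream function. There, Bonicatto and Marconi
\cite{BM} proved that mixing is no faster than $1/t$, so exponential mixers do
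not exist. The result closest to ours is due to Marconi \cite{Mar}, who
constructed a steady planar Sobolev field whose flow is not of bounded
variation. That statement leaves open whether some fractional regularity
survives. Our main result shows that none need survive, whatever the datum.

\begin{theorem}\label{t:main}
Let $d\ge2$, and let $\bar\theta$ be a non-constant function that belongs to
$W^{\sigma,1}_\loc(\R^d)$ for some $\sigma>0$. Let
$\omega:(0,\infty)\to(0,\infty)$ be nondecreasing, with
$\omega(h)/(h|\log h|)\to\infty$ as $h\to0$. There is a steady, compactly
supported, divergence-free field $v$, smooth outside one point, such that:
\begin{enumerate}[label=(\roman*)]
\item $v\in W^{1,p}(\R^d)$ for all $1\le p<\infty$, and
$|v(x)-v(y)|\le\omega(|x-y|)$ for all $x\neq y$;
\item if $d\ge3$, then $v\in W^{r,p}(\R^d)$ for all $r\ge1$ and $1\le p<\infty$
with $(r-1)p<d$;
\item $\theta(t,\cdot)\notin W^{s,q}_\loc(\R^d)$ for all $t\neq0$, $s>0$ and
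$1\le q<\infty$.
\end{enumerate}
\end{theorem}

For $\bar\theta\in C_c^\infty$ this contains \cite[Theorem~1]{ACM}. The
condition on $\omega$ cannot be relaxed to include $h|\log h|$, by the H\"older
estimate recalled above.

The proof uses no mixing flow. (A smooth steady exponential mixer on the
three-torus was found recently in \cite{JZ}.) It has two steps.
\begin{enumerate}[leftmargin=*,label={\bf Step \arabic*.}]
\item We build smooth steady fields, with norms polynomial in a parameter $N$,
that have many closed orbits of period about $N$. The period changes by an
amount comparable to $N$ between orbits that are exponentially close. After a
time of order $N$, this is incompatible with Sobolev regularity of a scalar that
varies along the orbits.
\item We place small, accelerated copies of these fields at places where
$\bar\theta$ is not constant.
\end{enumerate}
The scheme of Step~2 comes from \cite{ACM}, and the idea of adapting the
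positions to the datum comes from \cite{CEIM}. In Step~1 we use a Smale
horseshoe when $d\ge3$. When $d=2$ we use nested stream functions modelled on
Whitney's counterexample to the Sard property \cite{Whi}. Constructions of this
kind appear in \cite{ABC,Mar,JS,Pap}.

Conclusion (ii) is false in the plane, and our second result says by how much.
Let $\V^{r,p}$ be the class of steady, bounded, compactly supported,
divergence-free fields in $W^{r,p}(\R^d)$. Let $\V_*^{r,p}$ consist of those
that also belong to $W^{1,m}$ for every $m<\infty$, as the fields in
Theorem~\ref{t:main} do.

\begin{theorem}\label{t:plane}
Let $d=2$, $r>1$ and $1\le p<\infty$, and assume $\kappa:=(r-1)p<2$. Let
$\bar\theta$ be Lipschitz and non-constant. Below, $s>0$ and $1\le q<\infty$.
\begin{enumerate}[label=(\roman*)]
\item Suppose that $v\in\V_*^{r,p}$, or that $v\in\V^{r,p}$ and $\kappa\le1$.
Then $X_t$ and $\theta(t,\cdot)$ belong to $W^{s,q}_\loc$ for all $t$ whenever
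$sq<\kappa/2$.
\item There is $v\in\V_*^{r,p}$ such that $\theta(t,\cdot)\notin W^{s,q}_\loc$
whenever $t\ne0$ and $sq>\kappa/2$.
\item If $\kappa>1$, there are $\eta<\kappa/2$ and $v\in\V^{r,p}$ such that
$\theta(t,\cdot)\notin W^{s,q}_\loc$ whenever $t\neq0$ and $sq>\eta$.
\end{enumerate}
\end{theorem}

Together, the two theorems decide when a steady field can cause total loss.

\begin{corollary}\label{c:iff}
For $d\ge2$, $r\ge1$ and $1\le p<\infty$ the following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item for some $v\in\V^{r,p}$, some $\bar\theta\in C_c^\infty$ and some $t$, the
function $\theta(t,\cdot)$ lies in no $H^s$ with $s>0$;
\item for every nonzero $\bar\theta\in C_c^\infty$ there is $v\in\V^{r,p}$ for
which this happens at every $t\ne0$;
\item either $r=1$, or $d\ge3$ and $(r-1)p<d$.
\end{enumerate}
\end{corollary}

We add three comments.
\begin{enumerate}[leftmargin=*,label=(\arabic*)]
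\item The exponent $\kappa/2$ has a simple origin. A bound in $W^{r,p}$ allows
$\nabla v$ to oscillate with amplitude one, at a scale $\ell$, on a set of area
$\ell^\kappa$. The stream function varies by $\ell^2$ across each oscillation.
Back in a region of unit speed, the affected trajectories form strips of width
$\eps=\ell^2$ and total width $\eps^{\kappa/2}$.
\item The proof of Theorem~\ref{t:plane}(i) combines the maximal function
estimates of Crippa and De Lellis \cite{CDL} with a comparison of neighbouring
level curves, an idea used in \cite{BM,Mar}.
\item Part (iii) shows that the restriction $\kappa\le1$ in (i) is needed for
the larger class $\V^{r,p}$. For $1<\kappa<2$ the threshold in that class lies
in $[1/2,\kappa/2)$, and we do not determine it. We also do not treat the
borderline case $sq=\kappa/2$.
\end{enumerate}

Section~\ref{s:blocks} contains the building blocks. Section~\ref{s:loss} proves
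Theorem~\ref{t:main} and parts (ii) and (iii) of Theorem~\ref{t:plane}.
Section~\ref{s:pos} proves part (i) and the corollary. Appendix~\ref{s:app}
collects the facts on Sobolev spaces that we use.

\section{Examples of flows with rapidly varying period}\label{s:blocks}

Set $J=[-\frac12,\frac12]$ and $Q=J^d$. In this section $N$ is a large integer,
and $c,C>0$ denote constants independent of $N$.

\begin{definition}\label{d:block}
A \emph{family of blocks of exponent} $\eta\in(0,1)$ is a sequence $u_N$ of
smooth, steady, divergence-free fields on $\R^d$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $u_N$ is supported in $B(0,CN)$, $|u_N|\le C$, and $u_N=e_1$ on $Q$.
\item There are $\eps=\eps_N\le e^{-cN}$ and a union $E=E_N\subset J$ of
disjoint closed intervals of length $\eps$, with $|E|\ge N^{-2}\eps^\eta$.
\item There is a smooth function $T$ on $E$ such that every $x\in Q$ with
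$x_2\in E$ returns to itself at time $T(x_2)$, and
\begin{equation}\label{e:T}
cN\le T\le CN,\qquad cN/\eps\le -T'\le CN/\eps .
\end{equation}
\end{enumerate}
\end{definition}

\begin{proposition}\label{p:blocks}
{\rm(a)} For all $d\ge2$ and $\eta\in(0,1)$ there is a family of blocks of
exponent $\eta$ with $|\nabla u_N|\le C$ and
\begin{equation}\label{e:norm}
\|u_N\|_{W^{r,p}}\le C_{r,p}\,CN .
\end{equation}
This estimate holds for $0\le(r-1)p\le2\eta$ if $d=2$, and for $0\le(r-1)p<d$ if
$d\ge3$. Here $C$ is independent of $r$ and $p$, and $C_{r,p}$ depends only on
$r,p,d$.

{\rm(b)} If $d=2$ and $1<\kappa=(r-1)p<2$, there is a family of blocks of some
exponent $\eta<\kappa/2$ that satisfies \eqref{e:norm} for this pair $(r,p)$.
\end{proposition}

\subsection{Cells and patterns}
Write $z=(x,y)\in\R^2$ and $\nabla^\perp H=(H_y,-H_x)$. A \emph{cell} is a
smooth function $H$ such that $H-y$ has compact support in the interior of
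$J^2$. If the trajectory of $\nabla^\perp H$ issued from $(-\frac12,h)$ reaches
$(\frac12,h)$, we call $\tau_H(h)$ the time it takes. If an arc of $\{H=h\}$ is
a graph over a fixed $x$-interval, and $H_y>0$ on it, then the travel time and
its $h$-derivative are
\begin{equation}\label{e:time}
\int\frac{dx}{H_y}\qquad\text{and}\qquad-\int\frac{H_{yy}}{H_y^3}\,dx .
\end{equation}
The analogous formulas hold for graphs over a $y$-interval.

Fix an even function $\chi\in C_c^\infty(-\frac12,\frac12)$, equal to $1$ on
$[-\frac14,\frac14]$ and nonincreasing on $[0,\infty)$. The delay will be
produced by the cell
\[
H_*=y+\chi(x)\chi(y)(y^3-y).
\]
For $0<h<1/64$, the equation $(1-\chi(x))y+\chi(x)y^3=h$ defines a graph with
$0<y\le h^{1/3}$. On it, $\partial_yH_*\ge h/y$ and
$0\le\partial_y^2H_*\le2\partial_yH_*/y$. Moreover $y=h^{1/3}$ for
$|x|\le\frac14$. Hence \eqref{e:time} gives
\begin{equation}\label{e:slow}
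\tfrac16h^{-2/3}\le\tau_{H_*}(h)\le h^{-2/3},\qquad
\tfrac19h^{-5/3}\le-\tau_{H_*}'(h)\le2h^{-5/3}.
\end{equation}

A \emph{pattern} of ratio $\rho\in(0,\frac12)$ is a cell $P$ without critical
points, together with disjoint squares $S_i=z_i+\rho J^2$, $1\le i\le k$, in the
interior of $J^2$. Writing $z_i=(x_i,y_i)$, we require that
\[
P=c_i+\rho(y-y_i)\quad\text{on }S_i,
\]
and that the maps $\psi_i(h)=c_i+\rho^2h$ send $J$ to disjoint intervals in the
interior of $J$. A closed level curve would enclose a critical point. Thus each
level set of $P$ is a single curve running from left to right, and $\tau_P$ is
smooth on $J$.

Given a cell $K$, let $P\star K$ be the cell that equals
$c_i+\rho^2K((z-z_i)/\rho)$ on each $S_i$ and equals $P$ elsewhere. Let
$P^N\star K$ be the result of $N$ repetitions of this operation. The rescaling
preserves second derivatives, so
\begin{equation}\label{e:lip}
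\|\nabla^2(P^N\star K)\|_\infty\le
\max\{\|\nabla^2P\|_\infty,\|\nabla^2K\|_\infty\}.
\end{equation}
It also preserves travel times. The curve $\{P=\psi_i(h)\}$ meets the squares
only in one horizontal segment of $S_i$, which it crosses in time $1$. Therefore
\[
\tau_{P\star K}(\psi_i(h))=\tau_K(h)+\tau_P(\psi_i(h))-1
\]
whenever $\tau_K(h)$ is defined. For $w\in\{1,\dots,k\}^N$ set
$\psi_w=\psi_{w_1}\circ\dots\circ\psi_{w_N}$. Iterating, and summing a geometric
series for the derivative, we obtain
\begin{equation}\label{e:nest}
\tau_{P^N\star K}(\psi_w(h))=\tau_K(h)+g_w(h),\qquad
|g_w|\le CN,\quad|g_w'|\le C,
\end{equation}
with $C$ depending only on $P$.

Finally, $\nabla(P^N\star H_*-y)$ is a sum of $N+1$ terms, one for each
generation of squares. The $j$-th term is supported in a set of area
$(k\rho^2)^j$, and its derivatives of order $l$ are bounded by
$C_l\rho^{j(1-l)}$. By \eqref{e:interp},
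\begin{equation}\label{e:gen}
\|\nabla(P^N\star H_*-y)\|_{W^{r,p}}\le
C_{r,p}\,C\sum_{j=0}^N\big(k\rho^{2-(r-1)p}\big)^{j/p}.
\end{equation}

\subsection{Proof of Proposition~\ref{p:blocks}(a) in the plane}
We first build a closed track. Fix $b\ge1$. Let $\phi$ be a smooth unbounded
function with $\phi=0$ on $(-\infty,0]$ and $\phi'>0$ on $(0,\infty)$. Let
$\beta\in C_c^\infty(0,\infty)$ equal $1$ on $[b,3b]$. Set
\[
\Psi=\big(\phi(|x_1|-3N)^2+(x_2+2b)^2\big)^{1/2},\qquad
U=\beta(\Psi)\nabla^\perp\Psi .
\]
The field $U$ is divergence-free, its derivatives are bounded uniformly in $N$,
and its support has area and diameter at most $CN$. It equals $e_1$ on
$[-3N,3N]\times[-b,b]$. An orbit through this rectangle is closed and crosses
the rectangle once. Its period is $12N+T_0(x_2)$, where $T_0>0$ is smooth and
independent of $N$. Given a cell $H$, the field
\begin{equation}\label{e:insert}
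u_N=U+\big(\nabla^\perp(H-y)\big)(x_1-1,x_2)
\end{equation}
equals $e_1$ on $Q$. Wherever $\tau_H(x_2)$ is defined, its orbits through $Q$
have period $T=12N+T_0-1+\tau_H$.

Now define $\rho\in(0,\frac12)$ by $4\rho^2=\rho^{2\eta}$. Let
$c_1<\dots<c_4$ be the numbers $\pm\frac18,\pm\frac38$. Let $z_1,\dots,z_4$ be
the points $(\pm\frac14,\pm\frac14)$, ordered so that $y_i$ has the sign of
$c_i$. The homothety $z\mapsto(x_i,c_i)+\rho(z-z_i)$ maps $S_i$ into the open
quadrant of $J^2$ that contains $S_i$. Interpolate linearly between this map and
the identity, and cut off the generating vector field inside the quadrant. This
gives a diffeomorphism, equal to the identity outside a compact subset of the
four open quadrants, that agrees with the $i$-th homothety on each $S_i$. Its
second component $P$ is a pattern.

Use $H=P^N\star H_*$ in \eqref{e:insert}, and set
\begin{equation}\label{e:E}
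E=\bigcup_w\psi_w\big([N^{-3/2},2N^{-3/2}]\big),\qquad
\eps=\rho^{2N}N^{-3/2}.
\end{equation}
Then $|E|=\rho^{2\eta N}N^{-3/2}\ge N^{-2}\eps^\eta$. On $[N^{-3/2},2N^{-3/2}]$,
by \eqref{e:slow}, $\tau_{H_*}$ is comparable to $N$ and $-\tau_{H_*}'$ is
comparable to $N^{5/2}$. So \eqref{e:nest} gives \eqref{e:T} for large $N$. The
bounds on $u_N$ follow from \eqref{e:lip}, \eqref{e:gen} and \eqref{e:interp},
because $4\rho^{2-(r-1)p}\le1$. \qed

\subsection{Proof of Proposition~\ref{p:blocks}(a) in higher dimension}
Keep the maps $\psi_1,\dots,\psi_4$ and the definitions \eqref{e:E}. There is a
smooth divergence-free planar field $W(s,\cdot)$, compactly supported in
$(-\frac12,\frac12)\times\R^2$, whose flow map $\Phi$ from $s=-\frac12$ to
$s=\frac12$ satisfies
\[
\Phi(\psi_i(h),h')=(h,\psi_i(h'))\qquad\text{for }h,h'\in J.
\]
Indeed, move the four rectangles $\psi_i(J)\times J$ in three stages. First
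translate the $i$-th one vertically by $2i$. Next, by a horizontal translation
and an area-preserving diagonal scaling, deform it into $J\times(2i+\rho^2J)$.
Last, translate the four rectangles vertically and simultaneously to
$J\times\psi_i(J)$. The rectangles stay disjoint. Each motion is generated by a
polynomial stream function, which we cut off near the moving rectangle.

Take $b$ so large that $W(s,\cdot)$ is supported in $(-b,b)^2$. Regard $U$ as a
field on $\R^d$. In the slab $|x_1-j|\le\frac12$, add to it
\begin{itemize}[leftmargin=*]
\item $W(x_1-j,x_2,x_3)$, in the directions $e_2,e_3$, if $1\le j\le N$;
\item $(\nabla^\perp(H_*-y))(x_1-j,x_2)$, in the directions $e_1,e_2$, if
$j=N+1$;
\item $-W(j-x_1,x_2,x_3)$, in the directions $e_2,e_3$, if $N+2\le j\le2N+1$.
\end{itemize}
Multiply each of these fields, and $U$, by a fixed cutoff in the variables on
which it does not depend, equal to $1$ when they all lie in $[-b,b]$. This keeps
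the divergence zero. The sum $u_N$ has derivatives bounded uniformly in $N$, and
its support has measure at most $CN$. So \eqref{e:norm} follows from
\eqref{e:interp}.

Consider a point of $Q$ with $x_2=\psi_w(h)\in E$. The first $N$ slabs apply
$\Phi^N$ to $(x_2,x_3)$, after which $x_2=h$ and $x_3\in J$. The middle slab is
crossed in time $\tau_{H_*}(h)$, with no net change in $x_2,\dots,x_d$. The last
$N$ slabs apply $\Phi^{-N}$. Hence the orbit closes at time
$12N+T_0(x_2)-1+\tau_{H_*}(h)$, and \eqref{e:T} follows from \eqref{e:slow}.
\qed

\subsection{Proof of Proposition~\ref{p:blocks}(b)}
This part is used only for Theorem~\ref{t:plane}(iii). The idea is that along
the stagnation line of a strong shear, a weak perturbation is enough to change
the travel times.

Let $a=2-\kappa\in(0,1)$, and fix $\rho<\frac12$ with $2\rho^a>1$. Let $g$ be a
diffeomorphism of $\R$, equal to the identity outside a compact subset of the
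interior of $J$, with slope $\rho$ on $\pm\frac14+\rho J$. Then
$P=y+\chi(x)(g(y)-y)$ is a pattern with two squares, centred at
$(0,\pm\frac14)$. Set
\[
R=P^N\star H_*,\qquad \ell=\rho^N,\qquad \Gamma=(2\rho^a)^{N/(2p)} .
\]
The function $R$ is even in $x$, $R(0,\cdot)$ is nondecreasing, and
$|\nabla^2R|\le C$. By \eqref{e:gen}, $\|\nabla(R-y)\|_{W^{r,p}}\le C\Gamma^2$.

Let $(0,y_w)$ be the centre of the square of generation $N$ labelled by $w$. We
claim that
\begin{equation}\label{e:quad}
R(0,y_w)-R(0,y)\ge c\,(y_w-y)^2\qquad\text{for }-1\le y\le y_w-\ell/4 .
\end{equation}
Indeed, on the square of generation $j$ that contains $(0,y_w)$, the values of
$R(0,\cdot)$ fill an interval of length $\rho^{2j}$. The value
$R(0,y_w)=\psi_w(0)$ is at distance at least $c\rho^{2j}$ from its endpoints.
Apply this to the first such square that misses $(0,y)$. If there is none, the
left side of \eqref{e:quad} is at least $\ell^2/64$, by the formula for $H_*$.

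Define
\[
K=y+\Gamma\chi(\tfrac x4)\chi(\tfrac y4)\,x^2
-(1-\Gamma^{-1})\chi(\tfrac x2)\chi(\tfrac y2)\,y+\Gamma^{-1}(R-y).
\]
Then $K-y$ is supported in $(-2,2)^2$, and $K=\Gamma x^2+R/\Gamma$ on $J^2$. The
norms of $\nabla(K-y)$ in $L^\infty$ and in $W^{r,p}$ are at most $C\Gamma$. We
follow the level $h=\psi_w(\xi)/\Gamma$, for $\xi\in[N^{-6},2N^{-6}]$, from
$x=-2$ to $x=2$. Note that $dh/d\xi=\ell^2/\Gamma$. The curve is symmetric in
$x$, and consists of a tip, two sides and two outer arcs.

\emph{The tip.} With $Y=(y-y_w)/\ell$, this is the arc
$\Gamma^2x^2=\ell^2(\xi-Y^3)$, $Y\ge-\frac14$. It is crossed in time
\[
\int_{-1/4}^{\xi^{1/3}}\frac{dY}{\sqrt{\xi-Y^3}}
=c_0\,\xi^{-1/6}-\int_{-\infty}^{-1/4}\frac{dY}{\sqrt{\xi-Y^3}},
\]
where $c_0>0$. The last integral and its $\xi$-derivative are bounded.

\emph{The sides.} For $|x|\le\frac12$ and $-1\le y\le y_w-\ell/4$ we have
$\Gamma\le K_{xx}\le3\Gamma$ and $-1\le K(0,y)\le R(0,y)/\Gamma$. By
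\eqref{e:quad}, the level set in this rectangle consists of two graphs
$x=\pm x(y)$, on which $|K_x|\ge\Gamma|x|\ge c(y_w-y)$. By \eqref{e:time}, the
travel time is at most $CN$, and its $h$-derivative is bounded by
$C\Gamma/\ell^2$.

\emph{The outer arcs.} On $\{y\le-1\}\cup\{|x|\ge1,\ y\le1\}$ we have $K_y\ge1$
and $|K_{yy}|\le C\Gamma$. Also $K(x,-1)>h$ for $x(-1)<|x|\le1$, and $K(x,1)>h$
for $|x|\ge1$. So the curve continues in this region as a graph over
$x(-1)\le|x|\le2$. The travel time is at most $4$. Its $h$-derivative is bounded
by $C\Gamma$, since the endpoint satisfies $|\partial_hx(-1)|=1/|K_x|\le C$.

The total time is therefore $c_0\xi^{-1/6}$ plus a term of size $O(N)$ with
bounded $\xi$-derivative. In particular, minus its $\xi$-derivative is
comparable to $N^7$.

Let $P_1$ be the pattern $P$ with only one of its two squares retained. Let $n$
be the least integer with $\rho^{an}\le\Gamma^{-p}$, so that $n\le CN$. Use in
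\eqref{e:insert} the cell $H=P_1^n\star\tilde K$, where $\tilde K(z)=K(4z)/4$.
By \eqref{e:scale},
\[
\|\nabla(H-y)\|_{W^{r,p}}\le C\sum_{j<n}\rho^{aj/p}+C\rho^{an/p}\,\Gamma\le C,
\]
and $|\nabla H|\le C+C\rho^n\Gamma\le C$. The levels considered above give $2^N$
disjoint intervals of length $\eps=\rho^{2n}\ell^2N^{-6}/(4\Gamma)$. By
\eqref{e:nest}, estimate \eqref{e:T} holds on their union $E$. Finally,
\[
|E|=2^N\eps^{a/2}\,\eps^{\kappa/2}
\ge c\,\Gamma^{p-a/2}N^{-3a}\,\eps^{\kappa/2}.
\]
Since $p>a/2$, $\Gamma\ge e^{cN}$ and $\eps\ge e^{-CN}$, there is
$\eta<\kappa/2$ such that $|E|\ge\eps^\eta$ for all large $N$. \qed

\subsection{The effect of a block on a scalar}
Let $Q_E=\{x\in Q:x_2\in E\}$. For a function $f$ on $Q_E$, let $\Pi f$ be its
average in the variable $x_2$ over the interval of $E$ that contains $x_2$.

\begin{lemma}\label{l:sweep}
For every family of blocks there is $C_*\geq1$ with the following property. If
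$f\in L^1_\loc$ is carried to $g$ by the flow of $u_N$ in a time $t$ with
$|t|\ge C_*N$, then
\begin{equation}\label{e:sweep}
\fint_{Q_E}\int_J|f(x)-f(\xi,x_2,\dots,x_d)|\,d\xi\,dx
\le CN\fint_{Q_E}\big(|f-\Pi f|+|g-\Pi g|\big).
\end{equation}
\end{lemma}

\begin{proof}
We fix $x_3,\dots,x_d$, which we omit from the notation, and an interval $I$ of
$E$. On $J\times I$ write $\Pi f=F(x_1)$ and $\Pi g=G(x_1)$. We claim that
\begin{equation}\label{e:FG}
\eps\int_J\int_J|F(x_1)-G(\xi)|\,d\xi\,dx_1
\le CN\int_{J\times I}\big(|f-F|+|g-G|\big).
\end{equation}
This is symmetric in $f$ and $g$, so we may assume $t>0$.

Let $T_-<T_+$ be the extreme values of $T$ on $I$. By \eqref{e:T},
$T_+-T_-\ge cN$. If $C_*$ is large, there are thus at least $ct/N$ integers $k$
with
\[
(t+1)/T_+\le k\le(t-1)/T_- .
\]
For each of them, the function $a_k(h)=t-kT(h)$ maps an interval $I_k\subset I$
onto $[-1,1]$, and $0<a_k'\le Ct/\eps$. The intervals $I_k$ are disjoint,
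because $T>2$.

By periodicity, and since $u_N=e_1$ on $Q$, we have $g(x_1+a_k(h),h)=f(x_1,h)$
whenever $x_1$ and $x_1+a_k(h)$ lie in $J$. Set
$\Delta(a)=\int_{J\cap(J-a)}|F(x_1)-G(x_1+a)|\,dx_1$. Then
\[
\Delta(a_k(h))\le\int_J\big(|f-F|+|g-G|\big)(x_1,h)\,dx_1
\qquad\text{for }h\in I_k .
\]
On the other hand
$\int_{I_k}\Delta(a_k(h))\,dh\ge c\,\eps t^{-1}\int_{-1}^1\Delta$. Summing over
$k$ proves \eqref{e:FG}.

By the triangle inequality,
$\iint|F(x_1)-F(\xi)|\le2\iint|F(x_1)-G(\xi)|$. We replace $F$ by $f$, at the
cost of $2\int_{J\times I}|f-F|$. Summing over $I$ and integrating in
$x_3,\dots,x_d$ gives \eqref{e:sweep}.
\end{proof}

\section{Proof of the loss of regularity}\label{s:loss}

Let $\bar\theta\in L^1_\loc$ be non-constant. Suppose that for each $n\ge1$ we
are given a family of blocks of exponent $\eta_n$, where $\eta_n\to\eta_\infty$.
We shall use one block $u_N$ from the $n$-th family, with $N=N(n)$. The
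constants $c_n,C_n$ may depend on $n$ and $\bar\theta$, but not on $N$, on the
time, or on the Sobolev exponents. We set
\[
\lambda=\eps_N^{1/n},\qquad L=nC_*N ,
\]
where $C_*$ is the constant of Lemma~\ref{l:sweep} for the $n$-th family. For
fixed $n$, the scale $\lambda$ decays exponentially in $N$. Hence the conditions
\eqref{c:A}--\eqref{c:D} below all hold when $N(n)$ is large enough, and we
choose it so.

\subsection{Placement of the blocks}
The support of the distribution $\nabla\bar\theta$ is not empty. It has no
isolated points, because punctured balls are connected. So there are disjoint
open balls $B_n$, converging to a point $x_*$, such that $\bar\theta$ is
non-constant on each of them.

For given $n$, choose $i$ and $\varphi\in C_c^\infty(B_n)$ with
$\int\bar\theta\,\partial_i\varphi\ne0$. Testing difference quotients against
$\varphi$ gives
\[
\int_{\operatorname{supp}\varphi}|\bar\theta(y+ae_i)-\bar\theta(y)|\,dy
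\ge c_n|a|\qquad\text{for small }|a|.
\]
Let $K_n\subset B_n$ be a compact neighbourhood of
$\operatorname{supp}\varphi$, and let $O$ be a rotation with $Oe_1=e_i$. For
$y\in K_n$ put $f_y(x)=\bar\theta(y+\lambda Ox)$. By Fubini's theorem, for small
$\lambda$ the left side of \eqref{e:sweep} for $f_y$ has average at least
$c_n\lambda$ over $y\in K_n$. Thus there is $y_n\in K_n$ such that $f=f_{y_n}$
satisfies
\begin{equation}\label{e:osc}
\fint_{Q_E}\int_J|f(x)-f(\xi,x_2,\dots,x_d)|\,d\xi\,dx\ge c_n\lambda .
\end{equation}
We define
\[
v_n(y_n+\lambda Ox)=\lambda L\,Ou_N(x),\qquad v=\sum_nv_n .
\]
The field $v_n$ is compactly supported in $B_n$ provided that
\begin{equation}\label{c:A}\tag{A}
C_nN\lambda<\operatorname{dist}(K_n,\partial B_n).
\end{equation}
Then $v$ has compact support and is smooth outside $x_*$. In $B_n$ its flow is
that of $v_n$.

\subsection{Bounds on the velocity field}
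We have $|v_n|\le C_nN\lambda$. If \eqref{e:norm} holds for all the families,
then \eqref{e:scale} gives
\[
\|v_n\|_{W^{r,p}}\le C_{r,p}\,C_nN^2\lambda^{1-r+d/p}.
\]
When $(r-1)p<d$, the last exponent exceeds $1/n$ for all large $n$. So the
condition
\begin{equation}\label{c:B}\tag{B}
C_nN^2\lambda^{1/n}\le2^{-n}
\end{equation}
makes the series converge uniformly, and in all these spaces $W^{r,p}$ at once.
In particular $v$ is continuous and divergence-free.

Suppose in addition that $|\nabla u_N|\le C_n$, and let $\omega$ be as in
Theorem~\ref{t:main}. Put $h=\min\{|x-y|,\lambda\}$. Since
$N\le C_n|\log\lambda|$, we have $|v_n(x)-v_n(y)|\le C_nh|\log h|$. Hence $v$
has modulus of continuity $\omega$ if
\begin{equation}\label{c:C}\tag{C}
C_nh|\log h|\le2^{-n}\omega(h)\qquad\text{for }0<h\le\lambda .
\end{equation}

\subsection{Lower bound for the solution}
Let $B$ be a ball centred at $x_*$. For $0<s\le1$ and $1\le q<\infty$ set
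\[
[f]_{s,q}=\sup_{0<|z|\le1}|z|^{-s}\|f(\cdot+z)-f\|_{L^q(B)} .
\]
This is finite for $f\in W^{s,q}_\loc$. Fix $t\neq0$, and take $n$ so large that
$|t|\ge1/n$ and $B_n\subset B$. The function $f$ in \eqref{e:osc} is carried to
$g(x)=\theta(t,y_n+\lambda Ox)$ by the flow of $u_N$ in time $Lt$, and
$|Lt|\ge C_*N$. By Jensen's inequality,
\[
\int_{Q_E}|f-\Pi f|^q\le\frac1\eps\int_{-\eps}^\eps\int_Q
|f(x+he_2)-f(x)|^q\,dx\,dh\le2\lambda^{-d}\eps^{sq}[\bar\theta]_{s,q}^q .
\]
The same holds for $g$ and $\theta(t,\cdot)$. We combine these bounds with
\eqref{e:osc}, Lemma~\ref{l:sweep}, H\"older's inequality and
$|E|\ge N^{-2}\eps^{\eta_n}$. This yields
\[
[\bar\theta]_{s,q}+[\theta(t,\cdot)]_{s,q}
\ge c_nN^{-3}\lambda^{d+1}\eps^{\eta_n/q-s}.
\]
If $sq>\eta_\infty$, then $s-\eta_n/q\ge(d+2)/n$ for all large $n$, and the
right side is at least $c_nN^{-3}\lambda^{-1}$. We require
\begin{equation}\label{c:D}\tag{D}
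c_nN^{-3}\lambda^{-1}\ge n .
\end{equation}
Letting $n\to\infty$, we conclude that, for $0<s\le1$ and $sq>\eta_\infty$,
\begin{equation}\label{e:loss}
\bar\theta\in W^{s,q}_\loc\quad\Longrightarrow\quad
\theta(t,\cdot)\notin W^{s,q}_\loc\ \text{ for every }t\neq0 .
\end{equation}

\subsection{Proof of Theorem~\ref{t:main}}
Use Proposition~\ref{p:blocks}(a) with $\eta_n=1/(n+1)$. Conditions \eqref{c:B}
and \eqref{c:C} give (i) and (ii). By \eqref{e:loss},
$\theta(t,\cdot)\notin W^{s,1}_\loc$ for all small $s>0$ and all $t\neq0$. This
gives (iii), since $W^{s',q}_\loc\subset W^{s,1}_\loc$ for $s<s'$. \qed

\subsection{Proof of Theorem~\ref{t:plane}(ii) and (iii)}
For (ii), use for every $n$ the family of Proposition~\ref{p:blocks}(a) with
$\eta=\kappa/2$. For (iii), use the family of Proposition~\ref{p:blocks}(b).
Condition \eqref{c:B} puts $v$ in the required class, and \eqref{e:loss} gives
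the conclusion for $s\le1$. The case $s>1$ follows from the case $s=1$, because
$\eta<1$. \qed

\section{Propagation of regularity in the plane}\label{s:pos}

\subsection{Reductions and notation}
To prove Theorem~\ref{t:plane}(i) it is enough to show that, for every ball $B$,
every $t$ and every $\gamma<\kappa/2$,
\begin{equation}\label{e:goal}
\int_B|X_t(x+z)-X_t(x)|\,dx\le Ch^\gamma\qquad\text{for small }h=|z|.
\end{equation}
Indeed the integrand is bounded, so its $q$-th power obeys the same estimate.
This gives $X_t\in W^{s,q}_\loc$ for $sq<\gamma$, and the same follows for
$\bar\theta\circ X_{-t}$.

Replacing $v$ by $tv$, we take $t=1$. Since $\gamma<\kappa/2$, we may decrease
$\kappa$ slightly. By the embeddings recalled in Appendix~\ref{s:app}, we are
then in one of two cases:
\begin{enumerate}[label=(\Roman*)]
\item $\kappa<1$ and $p>1$;
\item $1<\kappa<2$, $p\ge2$, and $v\in W^{1,m}$ for all $m<\infty$.
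\end{enumerate}
In both, $r=1+\sigma$ with $\sigma=\kappa/p\in(0,1)$. By mollification and the
stability of the flow, we may assume that $v$ is smooth. The constants, and the
meaning of ``small'', will depend on $v$ only through bounds for its support,
its supremum and the Sobolev norms just listed.

Write $v=\nabla^\perp H$ and $A=\nabla v$, and use the operator norm for
matrices. Set
\[
G(x)=\Big(\int\frac{|A(x)-A(y)|^p}{|x-y|^{2+\kappa}}\,dy\Big)^{1/p},\qquad
\Omega(x,\ell)=\sup_{0<\ell'\le\ell}\fint_{B(x,\ell')}|A-A(x)| .
\]
Then $G$ is continuous and $\|G\|_{L^p}\le C$. By H\"older's inequality,
\begin{equation}\label{e:Omega}
\Omega(x,\ell)\le C\ell^\sigma G(x).
\end{equation}
Let $\vmin(x)$ and $\vmax(x)$ be the minimum and the maximum of $|v(X_s(x))|$
over $s\in[0,2]$. For $F\ge0$ set
\[
\av F(x)=\int_0^2F(X_s(x))\,ds .
\]
Since the flow preserves the measure, $\|\av F\|_{L^m}\le2\|F\|_{L^m}$ for
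$m\geq1$.

\subsection{Comparison of two trajectories}
We call a continuous function $M\ge|A|$ a \emph{majorant at scale} $R$ if, for
$|x-y|\le R$,
\begin{equation}\label{e:maj}
\begin{aligned}
|v(x)-v(y)|&\le(M(x)+M(y))\,|x-y|,\\
|H(x)-H(y)-\nabla H(y)\cdot(x-y)|&\le(M(x)+M(y))\,|x-y|^2 .
\end{aligned}
\end{equation}
By Lemma~\ref{l:point} and \eqref{e:Omega}, suitable constant multiples of the
local maximal function $\mathcal M_RA$ and of $|A|+R^\sigma G$ are majorants.

The next lemma replaces Gr\"onwall's exponential by a linear bound. The
conservation of $H$ controls the distance between two orbits in the normal
direction. We control the tangential distance by adjusting the clock on one of
them.

\begin{lemma}\label{l:two}
There is an absolute constant $C_1\ge1$ with the following property. Let $M$ be
a majorant at scale $R$, let $\eps>0$, and let $x,y$ satisfy
\[
|H(x)-H(y)|\le\eps,\qquad(|v(x)|+|v(y)|)\,|x-y|\le\eps .
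\]
Assume that at both points
\begin{equation}\label{e:hyp}
\vmin\ge C_1\eps/R,\qquad\av{M\one_{\{|v|^2\le C_1\eps M\}}}\le1 .
\end{equation}
Then
\begin{equation}\label{e:two}
|X_1(x)-X_1(y)|\le C_1\eps\,\big(\Theta(x)+\Theta(y)\big),\qquad
\Theta:=\frac1\vmin+\vmax\,\av{M|v|^{-2}} .
\end{equation}
\end{lemma}

\begin{proof}
Let $C_0=20e^{15}$ and $C_1=200C_0$. By symmetry assume $\vmax(y)\le\vmax(x)$.
For $s\in[0,1]$ put $\xi=X_s(x)$ and $\zeta=X_{\tau(s)}(y)$, and set
\[
w=\zeta-\xi,\quad m=M(\xi)+M(\zeta),\quad
\nu=|v(\xi)|+|v(\zeta)|,\quad Z=\nu|w| .
\]
The clock $\tau$ is a solution of
\[
\tau'=1-\pi\big(50\,m\,\nu^{-2}\,v(\zeta)\cdot w\big),\qquad\tau(0)=0,
\]
where $\pi$ is the projection of $\R$ onto $[-\frac12,\frac12]$. It exists by
Peano's theorem, and $\frac12\le\tau'\le\frac32$.

We claim that $Z<C_0\eps$ on $[0,1]$. Otherwise, since $Z(0)\le\eps$, there is
an interval on which $Z$ goes from $10\eps$ to $C_0\eps$ and stays between these
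values. We work on this interval. There $|w|\le R$, by \eqref{e:hyp}. Since
$w'=v(\zeta)-v(\xi)+(\tau'-1)v(\zeta)$ and $\nu'\le\frac32m\nu$, we have
\begin{equation}\label{e:logZ}
(\log Z)'\le\tfrac52m+(\tau'-1)\,\frac{v(\zeta)\cdot w}{|w|^2}.
\end{equation}
The last term is never positive.

Consider a time at which $m|w|\le\nu/100$. Then the argument of $\pi$ lies in
$[-\frac12,\frac12]$. By \eqref{e:maj} and the conservation of $H$,
\[
|v(\zeta)|\ge0.49\,\nu,\qquad
|\nabla H(\zeta)\cdot w|\le\eps+m|w|^2\le0.11\,Z .
\]
The vectors $v(\zeta)$ and $\nabla H(\zeta)$ are orthogonal and have the same
length, so $(v(\zeta)\cdot w)^2\ge Z^2/5$. The last term in \eqref{e:logZ} is
then at most $-10m$, and $(\log Z)'\le0$.

At the remaining times, $\nu^2\le100\,mZ\le100\,C_0\eps m$. At whichever of
$\xi,\zeta$ has the larger value of $M$, we thus have $m\le2M$ and
$|v|^2\le C_1\eps M$. By \eqref{e:hyp} and $\tau'\ge\frac12$, the integral of
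$m$ over these times is at most $2+4=6$. Hence $Z$ grows at most by the factor
$e^{15}$. This contradiction proves the claim.

It follows that $|w(1)|\le C_0\eps/\vmin(x)$, and that
\[
|\tau(1)-1|\le50\,C_0\eps\int_0^1\frac m{\nu^2}\,ds
\le100\,C_0\eps\,\big(\av{M|v|^{-2}}(x)+\av{M|v|^{-2}}(y)\big).
\]
Since $|X_1(x)-X_1(y)|\le|w(1)|+\vmax(y)\,|\tau(1)-1|$, we obtain \eqref{e:two}.
\end{proof}

It remains to show that few trajectories pass from high speed to low speed.

\subsection{Proof of Theorem~\ref{t:plane}(i) in case (I)}
We first show that
\begin{equation}\label{e:level}
\big|\{|A|>\mu,\ |v|\le b\}\big|\le C\mu^{-p-\kappa}b^\kappa
\qquad\text{for all }\mu,b>0 .
\end{equation}
We may assume $b\le\|v\|_\infty$. Let $f$ be a component of $v$, and let
$\varphi\ge0$ be a fixed cutoff equal to $1$ on the support of $v$. The
truncation of $f$ at the heights $\pm2b$ is
$g=\frac12(|f+2b\varphi|-|f-2b\varphi|)$. By \eqref{e:BM},
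$\|g\|_{W^{1+\sigma,p}}\le C$. The mollification $g_\ell$ at scale $\ell$
therefore satisfies
\[
|\nabla g_\ell|\le Cb/\ell,\qquad
\|\nabla g-\nabla g_\ell\|_{L^p}^p\le C\ell^\kappa .
\]
Choose $\ell$ so that the first bound equals $\mu/4$. Chebyshev's inequality
gives $|\{|\nabla g|>\mu/2\}|\le C\mu^{-p}(b/\mu)^\kappa$. Since
$\nabla g=\nabla f$ where $|v|\le b$, estimate \eqref{e:level} follows.

Let $V\ge1$ be a bound for $|v|$. We take
\[
R=h^{1/2},\qquad\eps=2Vh,\qquad\delta=C_1\eps/R=2C_1Vh^{1/2},
\]
so that $\delta^2>C_1\eps$. With the majorant $M=C(|A|+R^\sigma G)$, set
\[
F=M\,\one_{\{M>1\}}\min\{1,\delta^2M|v|^{-2}\}.
\]
Where $R^\sigma G\ge|A|$ we have $F\le M^p\le CR^\kappa G^p$. Elsewhere
$M\le C|A|$. We split this second region according to the dyadic number
$\mu\ge1$ with $\mu<M\le2\mu$, and the least $j\ge0$ with
$|v|\le2^j\delta\sqrt\mu$. By \eqref{e:level},
\begin{equation}\label{e:F}
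\int F\le CR^\kappa+C\sum_{\mu,j}\mu\,4^{-j}\,\mu^{-p-\kappa}
(2^j\delta\sqrt\mu)^\kappa\le C\delta^\kappa .
\end{equation}

Along a trajectory, the function $\phi=\delta^2/(\delta^2+|v|^2)$ satisfies
$|\phi'|\le2M\phi\le2\phi+2F$. Since $2e^4<110$, Gr\"onwall's lemma gives
\begin{equation}\label{e:harnack}
\frac{\delta^2}{\delta^2+\vmin^2}
\le110\Big(\frac{\delta^2}{\delta^2+\vmax^2}+\av F\Big).
\end{equation}
In particular, if $\av F\le10^{-6}$ and $\vmin\le k\delta$ with $1\le k\le22$,
then $\vmax\le21k\delta$.

Let $y=x+z$. We discard the points $x$ for which $\av F(x)+\av F(y)>10^{-6}$ or
$|v(x)-v(y)|>\delta$. They form a set of measure at most
$C\delta^\kappa+Ch/\delta\le C\delta^\kappa$. For the other points there are two
possibilities.

Suppose $\vmin\le\delta$ at one of $x,y$. Then $\vmax\le21\delta$ at that point.
At the other point $\vmin\le22\delta$, and so $\vmax\le C\delta$. Thus
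$|X_1(x)-X_1(y)|\le C\delta$.

Suppose instead that $\vmin>\delta$ at both points. Along the two trajectories,
\[
M\one_{\{|v|^2\le C_1\eps M\}}\le F,\qquad
\delta^2M|v|^{-2}\le F+\delta^2\vmin^{-2}.
\]
The first inequality shows that Lemma~\ref{l:two} applies. The second, together
with \eqref{e:harnack}, gives
\[
\eps\Theta\le\delta+C\,\vmax\big(\av F+\delta^2\vmax^{-2}\big)
\le C\big(\delta+\av F\big).
\]

In both situations $|X_1(x)-X_1(y)|\le C(\delta+\av F(x)+\av F(y))$. By
\eqref{e:F}, the integral in \eqref{e:goal} is at most
$C\delta^\kappa\le Ch^{\kappa/2}$. \qed

\subsection{Proof of Theorem~\ref{t:plane}(i) in case (II)}
For $\kappa>1$, estimate \eqref{e:level} fails along the stagnation line of a
shear. A shear does not change the speed of a particle, however, and we have the
following substitute. Fix $0<\alpha<1/20$ so small that
$\kappa'=\kappa-(2p+3)\alpha>0$.

\begin{lemma}\label{l:speed}
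In case {\rm(II)}, for all $\delta>0$,
\[
\big|\{\vmin\le\delta,\ \vmax\ge\delta^{1-2\alpha}\}\big|\le C\delta^{\kappa'} .
\]
\end{lemma}

\begin{proof}
The set lies in the support of $v$, so we may assume that $\delta$ is small. Put
$\Lambda=\delta^{-\alpha}$. Since $A$ is bounded in every $L^m$, the sets
$\{|A|>\Lambda\}$ and $\{\av{|A|^2}>\Lambda\}$ have measure at most $C\delta^2$.

\emph{Step 1: nondegenerate slow points.} We show that the set
\[
S=\{|v|\le3\delta,\ |A|\le\Lambda,\ |\det A|\ge1\}
\]
has measure at most $C\Lambda^{2p+2}\delta^\kappa$. We may discard the points
where $\delta^\sigma G>\Lambda^{-2}$, which have measure at most
$C\Lambda^{2p}\delta^\kappa$. For a remaining $x\in S$, let $\ell(x)$ be the
first radius $\ell$ among $2\delta,4\delta,\dots$ such that either $\ell\ge1$,
or the mean oscillation of $A$ on $B(x,\ell)$ exceeds $\Lambda^{-2}$. By
\eqref{e:Omega} and a telescoping sum,
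\[
\Omega(x,\ell(x)/2)\le C\Lambda^{-2}|\log\delta| .
\]
Let $S_\ell$ be the set where $\ell(x)=\ell$. If $x,y\in S_\ell$ and
$|x-y|\le\ell/2$, then \eqref{e:point2} gives, for small $\delta$,
\[
|v(y)-v(x)-A(x)(y-x)|\le|x-y|/(2\Lambda).
\]
Since $|A(x)^{-1}|=|A(x)|/|\det A(x)|\le\Lambda$, we deduce
$|x-y|\le12\Lambda\delta$. So $S_\ell$ is covered by the balls of radius
$12\Lambda\delta$ centred at the points $x_i$ of a maximal $\ell/2$-separated
subset of $S_\ell$.

If $\ell\ge1$, there are at most $C$ such points. If $\ell<1$, the definition of
$\ell(x_i)$ and H\"older's inequality give
\[
\Lambda^{-2p}\le C\ell^{\kappa-2}\int_{B(x_i,\ell)}G^p .
\]
These balls have bounded overlap, so there are at most
$C\Lambda^{2p}\ell^{\kappa-2}$ points. Summing
$|S_\ell|\le C\Lambda^{2p+2}\delta^2\ell^{\kappa-2}$ over $\ell$ proves the
bound on $|S|$.

\emph{Step 2: degenerate slow points.} We prove the same bound for
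\[
S'=\Big\{x:\ |v(x)|\le3\delta,\
\max_{|s|\le2}|v(X_s(x))|\ge\Lambda^2\delta\Big\}.
\]
Put $\ell=2\Lambda^2\delta$. Outside a set of measure at most
$C\delta^2+C\Lambda^p\ell^\kappa\le C\Lambda^{2p+2}\delta^\kappa$, we have
\begin{equation}\label{e:good}
|A(x)|\le\Lambda,\qquad
\ell^\sigma\Big(G(x)+\int_{-2}^2G(X_s(x))\,ds\Big)\le\Lambda^{-1}.
\end{equation}
It is enough to show that no $x\in S'\setminus S$ satisfies \eqref{e:good}.

For such a point, $A_0=A(x)$ has trace zero and $|\det A_0|<1$. Hence
$A_0^2=-(\det A_0)I$, and $|e^{sA_0}|\le C\Lambda$ for $|s|\le2$. The velocity
$u(s)=v(X_s(x))$ solves
\[
u'=A_0u+\big(A(X_s(x))-A_0\big)u .
\]
Let $s_1$ be a time of least absolute value with $|u(s_1)|=\Lambda^2\delta$.
Between $0$ and $s_1$ the trajectory stays within distance $\ell$ of $x$. By
\eqref{e:point2}, \eqref{e:Omega} and \eqref{e:good}, the integral of
$|A(X_s(x))-A_0|$ over these times is at most $C/\Lambda$. Duhamel's formula and
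Gr\"onwall's lemma give $|u(s_1)|\le C\Lambda\delta$. This is a contradiction
for small $\delta$.

\emph{Step 3: conclusion.} Suppose that $\vmin(x)\le\delta$,
$\vmax(x)\ge\Lambda^2\delta$ and $\av{|A|^2}(x)\le\Lambda$. Take an interval of
length $1/\Lambda$ in $[0,2]$ that contains a time of minimal speed. The
integral of $|A(X_s(x))|$ over it is at most $1$, so the speed stays below
$3\delta$ there. Hence $\av{\one_{S'}}(x)\ge1/\Lambda$. The set of such points
has measure at most $2\Lambda|S'|\le C\delta^{\kappa'}$.
\end{proof}

From now on $\Lambda=h^{-\alpha}$ and $R=1$. We use the majorant
$M=C\mathcal M_1A$, which is bounded in $L^m$ for all $1<m<\infty$. Set
\[
D=\frac{\vmax+h}{\vmin+h}.
\]
Suppose that $D\ge4\Lambda^2$, and let $\delta=2^jh$, $j\ge0$, satisfy
$\delta/2<\vmin+h\le\delta$. Then
$\vmax\ge\Lambda^2\delta\ge\delta^{1-2\alpha}$. Summing Lemma~\ref{l:speed} over
$j$, we find
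\begin{equation}\label{e:D}
\big|\{D\ge4\Lambda^2,\ \vmin+h\le b\}\big|\le Cb^{\kappa'}
\qquad\text{for all }b>0 .
\end{equation}
Since $\vmin+h\le C/D$, it follows that $|\{D\ge L\}|\le CL^{-\kappa'}$ for
$L\ge4\Lambda^2$. As $\kappa'<2$, on any fixed ball we get
\begin{equation}\label{e:intD}
\int\min\{1,hD^2\}\le C\Lambda^4h^{\kappa'/2}.
\end{equation}

Call a point exceptional if $M>\Lambda$, or $\av{M^2}>\Lambda$, or both
$D\ge4\Lambda^2$ and $\vmin\le\Lambda h^{1/2}$. By \eqref{e:D}, the exceptional
points have measure at most $C\Lambda^2h^{\kappa'/2}$. Let $x$ and $y=x+z$ be
non-exceptional, and put $\nu=|v(x)|+|v(y)|$.

If $\nu\le\Lambda^7h$, then $\vmin\le\Lambda h^{1/2}$ at both points. Hence
$D<4\Lambda^2$ and $\vmax\le C\Lambda^9h$ at both points, and
$|X_1(x)-X_1(y)|\le C\Lambda^9h$.

If $\nu>\Lambda^7h$, put $\eps=2\nu h$. For small $h$, \eqref{e:maj} gives
$|H(x)-H(y)|\le\eps$ and $|v(x)|,|v(y)|\ge\nu/3$. At each of the two points,
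either $\vmin>\Lambda h^{1/2}$, or $D<4\Lambda^2$ and so
$\vmin\ge\nu/(13\Lambda^2)$. In both cases $\vmin\ge h$ and
$\vmin^2\ge c\Lambda^2\eps$. For small $h$ this implies $\vmin\ge C_1\eps$, and
it shows that $|v|^2\le C_1\eps M$ can hold on the two trajectories only where
$M\ge\Lambda$. Since $\av{M^2}\le\Lambda$, condition \eqref{e:hyp} is satisfied.
At both points $\eps\le6h\vmax$, $\vmax/\vmin\le2D$ and $\av M\le\Lambda$. So
Lemma~\ref{l:two} gives
\[
|X_1(x)-X_1(y)|\le C\Lambda h\big(D(x)^2+D(y)^2\big).
\]

The left side is also bounded by a constant. By \eqref{e:intD}, the integral in
\eqref{e:goal} is at most $C\Lambda^9h^{\kappa'/2}$. This is at most $Ch^\gamma$
if $\alpha$ was chosen small enough. \qed

\subsection{Proof of Corollary~\ref{c:iff}}
Theorem~\ref{t:main} shows that (c) implies (b), and (b) implies (a). Suppose
that (c) fails. If $(r-1)p\ge d$, then $v$ is log-Lipschitz. So
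$\theta(t,\cdot)$ is H\"older continuous with compact support, and lies in some
$H^s$ with $s>0$. Otherwise $d=2$ and $0<\kappa<2$. After lowering $r$ we may
assume $\kappa\le1$, and Theorem~\ref{t:plane}(i) gives $\theta(t,\cdot)\in H^s$
for $s<\kappa/4$. In both cases (a) fails. \qed

\appendix

\section{Fractional Sobolev spaces and pointwise estimates}\label{s:app}

For non-integer $r$, the space $W^{r,p}$ is the Sobolev--Slobodeckij space,
defined by the Gagliardo seminorm of the derivatives of order
$\lfloor r\rfloor$. We write $H^s=W^{s,2}$. The following facts are standard;
see \cite{BCD,Tri}. For $0<\lambda\le1$,
\begin{equation}\label{e:scale}
\|f(\cdot/\lambda)\|_{W^{r,p}}\le\lambda^{d/p-r}\|f\|_{W^{r,p}} .
\end{equation}
Suppose that $\ell\le1$, and that $|\nabla^lf|\le\ell^{1-l}$ for $0\le l\le d+2$.
Interpolation between $L^p$ and $W^{d+2,p}$ then gives, for $r<d+2$,
\begin{equation}\label{e:interp}
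\|f\|_{W^{r,p}}\le C_{r,p}\,\ell^{1-r}\,|\operatorname{supp}f|^{1/p}.
\end{equation}

If $(r-1)p\ge d$, then $W^{r,p}$ embeds in $B^1_{\infty,\infty}$, whose elements
are log-Lipschitz. Let now $0<\tilde\kappa<\kappa=(r-1)p$. If $p=1$, the Sobolev
embedding gives $W^{r,1}\subset W^{1+\tilde\kappa/\tilde p,\tilde p}$ for
$\tilde p>1$ close to $1$. If $p<2$, H\"older's inequality on the
Littlewood--Paley blocks gives
$W^{r,p}\cap W^{1,m}\subset W^{1+\tilde\kappa/2,2}$ for large $m$.

We also use a theorem of Bourdaud and Meyer \cite{BoM} and Oswald \cite{Osw}. If
$1<p<\infty$ and $0<\sigma<1/p$, then for real-valued $f$,
\begin{equation}\label{e:BM}
\big\||f|\big\|_{W^{1+\sigma,p}(\R^d)}\le C\|f\|_{W^{1+\sigma,p}(\R^d)} .
\end{equation}

Let $\mathcal M_Rg(x)=\sup_{0<\ell\le R}\fint_{B(x,\ell)}|g|$. The next
inequalities are well known, and we include the short proof.

\begin{lemma}\label{l:point}
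Let $f$ be smooth, let $k\in\{1,2\}$, and let $T_xf$ be the Taylor polynomial of
$f$ of degree $k-1$ at $x$. For $0<|x-y|\le R$,
\begin{equation}\label{e:point1}
|f(y)-T_xf(y)|\le C|x-y|^k
\big(\mathcal M_R\nabla^kf(x)+\mathcal M_R\nabla^kf(y)\big).
\end{equation}
Moreover, in the notation of Section~\ref{s:pos},
\begin{equation}\label{e:point2}
|A(x)-A(y)|+\frac{|v(y)-v(x)-A(x)(y-x)|}{|x-y|}
\le C\big(\Omega(x,R)+\Omega(y,R)\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell=|x-y|$, and let $B'$ be the ball with diameter $[x,y]$. It is
contained in $B(x,\ell)\cap B(y,\ell)$. Taylor's formula with integral remainder
gives
\[
\fint_{B(x,\ell)}|f-T_xf|\le\ell^k\mathcal M_R\nabla^kf(x),
\]
and the same holds at $y$. Hence the mean of $|T_xf-T_yf|$ over $B'$ is bounded
by the right side of \eqref{e:point1}. For a polynomial of degree at most one,
this mean controls the supremum over $B'$. Evaluating at $y$ gives
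\eqref{e:point1}.

The first term in \eqref{e:point2} is estimated by averaging
$|A(x)-A|+|A-A(y)|$ over $B'$. For the second, apply \eqref{e:point1} with $k=1$
to $f(z)=v(z)-A(x)z$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} G.~Alberti, S.~Bianchini, G.~Crippa, Structure of level sets and
Sard-type properties of Lipschitz maps, \emph{Ann. Sc. Norm. Super. Pisa Cl.
Sci. (5)} 12 (2013), 863--902.

\bibitem{ACMmix} G.~Alberti, G.~Crippa, A.~L.~Mazzucato, Exponential
self-similar mixing by incompressible flows, \emph{J. Amer. Math. Soc.} 32
(2019), 445--490.

\bibitem{ACM} G.~Alberti, G.~Crippa, A.~L.~Mazzucato, Loss of regularity for the
continuity equation with non-Lipschitz velocity field, \emph{Ann. PDE} 5 (2019),
Paper No.~9.

\bibitem{BCD} H.~Bahouri, J.-Y.~Chemin, R.~Danchin, \emph{Fourier Analysis and
Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{BM} P.~Bonicatto, E.~Marconi, Regularity estimates for the flow of BV
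autonomous divergence-free vector fields in $\R^2$, arXiv:1910.03277.

\bibitem{BoM} G.~Bourdaud, Y.~Meyer, Fonctions qui op\`erent sur les espaces de
Sobolev, \emph{J. Funct. Anal.} 97 (1991), 351--360.

\bibitem{BN1} E.~Bru\`e, Q.-H.~Nguyen, Sharp regularity estimates for solutions
of the continuity equation drifted by Sobolev vector fields, \emph{Anal. PDE} 14
(2021).

\bibitem{BN2} E.~Bru\`e, Q.-H.~Nguyen, Sobolev estimates for solutions of the
transport equation and ODE flows associated to non-Lipschitz drifts,
arXiv:1905.02995.

\bibitem{CDL} G.~Crippa, C.~De~Lellis, Estimates and regularity results for the
DiPerna--Lions flow, \emph{J. Reine Angew. Math.} 616 (2008), 15--46.

\bibitem{CEIM} G.~Crippa, T.~Elgindi, G.~Iyer, A.~L.~Mazzucato, Growth of
Sobolev norms and loss of regularity in transport equations, arXiv:2109.14975.

\bibitem{DL} R.~J.~DiPerna, P.-L.~Lions, Ordinary differential equations,
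transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989), 511--547.

\bibitem{GG} M.~Ghisi, M.~Gobbino, Residual pathologies, arXiv:1908.09496.

\bibitem{Jab} P.-E.~Jabin, Critical non Sobolev regularity for continuity
equations with rough force fields, arXiv:1507.05104.

\bibitem{JZ} N.~Jiang, W.~Zhang, A smooth autonomous flow with exponential
mixing on the three-torus, arXiv:2610.15717.

\bibitem{JS} C.~J.~P.~Johansson, M.~Sorella, Anomalous dissipation via
spontaneous stochasticity with a two-dimensional autonomous velocity field,
arXiv:2409.03599.

\bibitem{Mar} E.~Marconi, Differentiability properties of the flow of 2d
autonomous vector fields, arXiv:2101.07871.

\bibitem{Osw} P.~Oswald, On the boundedness of the mapping $f\to|f|$ in Besov
spaces, \emph{Comment. Math. Univ. Carolin.} 33 (1992), 57--66.

\bibitem{Pap} U.~Pappalettera, Failure of the weak Sard property without
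anomalous dissipation, arXiv:2607.27044.

\bibitem{Tri} H.~Triebel, \emph{Theory of Function Spaces}, Birkh\"auser, 1983.

\bibitem{Whi} H.~Whitney, A function not constant on a connected set of critical
points, \emph{Duke Math. J.} 1 (1935), 514--517.

\end{thebibliography}

\end{document}
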